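\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
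\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\jet}{\operatorname{jet}}

\begin{document}

\title[Local resolution with singly exponential complexity]{Local resolution of singularities with singly exponential complexity\\ (with an appendix on non-uniruled divisors and multiplier ideals)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective variety of dimension $n$ and degree $\delta$, with an ideal generated in degree $d$. We construct a local resolution of $X$ and of the ideal by smooth, generically finite charts whose number and degrees are at most $(2d\delta)^{n^{O(1)}}$. It follows that the number of non-uniruled exceptional divisors of any resolution of $X$ is singly exponential in the dimension.
\end{abstract}
\maketitle

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

The subject of this paper is the size of a resolution of singularities. Hironaka's theorem \cite{Hir} was turned into an algorithm by Bierstone--Milman \cite{BM2}, Villamayor \cite{Vi}, W\l odarczyk \cite{Wl} and others. Bierstone, Grigoriev, Milman and W\l odarczyk \cite{BGMW} proved that, in dimension $n$, the number of charts and the degrees produced by this algorithm are bounded by a function in the Grzegorczyk class $\mathcal E^{n+3}$; see also \cite{BGMW2}. In these estimates every new dimension costs one more nested recursion.

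Better bounds are known for \emph{local} resolution, where the variety is covered by smooth charts which may be ramified and need not glue. The complex cells of Binyamini and Novikov \cite{BN} give such a covering whose complexity is polynomial in the degree for each fixed dimension. However, an induction which passes from a hypersurface to its discriminant, as in the methods of Jung and de Jong \cite{Ko,dJ}, squares the degree at every step. It therefore leads to bounds which are at best doubly exponential in $n$. By contrast, the irreducible components of a variety can be found with singly exponential complexity \cite{Gr}. It is natural to ask on which side resolution lies.

Our main result (Theorem \ref{main}) is that local resolution has singly exponential size. We know of no earlier singly exponential bound for any form of resolution of arbitrary varieties, and exponential growth cannot be avoided. The theorem also gives information about all global resolutions. A non-uniruled exceptional divisor occurs on every resolution, and we show that there are only singly exponentially many such divisors (Theorem \ref{nonuni}).

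The proof fibres the variety by curves, but it does not pass to the base. The induction goes instead to hypersurfaces of the variety itself, which we call \emph{slices}. Three points make this work.
\begin{enumerate}
\item A variant of Albanese's projection method gives a model on which the local degree and the local ramification of a general projection are bounded in terms of $n$ alone.
\item On this model, the way in which the curves degenerate near a point is determined by boundedly many derivatives of Wronskians of adjoint forms. These functions have much smaller degree than the discriminant.
\item A chart on a slice which makes these functions monomial can be thickened, by a disc or an annulus, to a chart on the variety.
\end{enumerate}
As a result, one step of the induction replaces the size $S$ of the problem by $C(n)S^{1+1/n}$. After $n$ steps the exponent of $S$ is still less than $3$.

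Several ideas are borrowed. Albanese's method \cite{Al} is explained in \cite{Ko}, and Mumford \cite{Mu} relates it to stability. Coverings by discs and annuli are the basis of \cite{BN}. Reading a radius of convergence from finitely many derivatives is familiar from $p$-adic differential equations \cite{DR}. Lemma \ref{adjoint}(2) is a standard algebraic substitute for the Ohsawa--Takegoshi theorem. Our notion of local resolution is close to that in Gabber's weak local uniformization theorem \cite{ILO}.

\begin{remark}
Our charts are generically finite over $X$, in general not birational, and they are not canonical. We bound their number and degrees, not the bit complexity of computing them. We do not settle whether there is a \emph{global} resolution of singly exponential degree. Hironaka's theorem and semistable reduction are used in the proof, but only qualitatively.
\end{remark}

The theorems are stated in Section 1. Section 2 introduces frames, sizes and adjoint forms. Section 3 constructs the model with bounded ramification, and Section 4 studies the Wronskians. The algorithm is described in Section 5 and its output is estimated in Section 6. The applications are proved in the appendix.

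\section{Formulation of the main theorems}

Varieties are irreducible and defined over $\CC$. Let $X$ be a projective variety of dimension $n\ge1$ and degree $\delta$ in some projective space. Let $\cI\ne0$ be a sheaf of ideals on $X$ generated by forms of degree $d\ge1$.

\begin{definition}
A \emph{chart} consists of an $n$-dimensional subvariety of $X\times\PP^n$ dominating $X$, its normalization $(\phi,t):\widetilde X\to X\times\PP^n$, and an open set $U\subset\widetilde X$, such that:
\begin{enumerate}
\item $t=(t_1,\dots,t_n)$ is an \'etale morphism $U\to\bA^n$; in particular $U$ is smooth;
\item $\cI\cdot\cO_U$ is locally generated by a monomial in $t_1,\dots,t_n$.
\end{enumerate}
The \emph{degree} of the chart is that of the subvariety in the Segre embedding. A finite family of charts is a \emph{local resolution} of $(X,\cI)$ if every valuation of $\CC(X)/\CC$ has, for one of the charts, an extension to $\CC(\widetilde X)$ with centre in $U$.
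\end{definition}

There is an absolute constant $c$ such that the next three theorems hold with
$$B=(d\delta)^{cn^4}(n+1)^{cn^7}.$$

\begin{theorem}[Local resolution]\label{main}
The pair $(X,\cI)$ has a local resolution by at most $B$ charts, each of degree at most $B$.
\end{theorem}

A \emph{divisor over $X$} is a prime divisor on a normal birational model, identified with its valuation.

\begin{theorem}[Non-uniruled divisors]\label{nonuni}
At most $B$ non-uniruled divisors over $X$ have centre in $V(\cI)$, and the order of $\cI$ along each of them is at most $B$. Every resolution of $X$ has at most $\delta^{2cn^4}(n+1)^{cn^7}$ non-uniruled exceptional divisors.
\end{theorem}

\begin{theorem}[Multiplier ideals]\label{mult}
If $X$ is smooth, there is a set of at most $B$ divisors over $X$ which computes the multiplier ideals of $\cI^\gamma$ for all $\gamma>0$ simultaneously.
\end{theorem}

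\begin{remarks}
(1)\, If $X\subset\PP^N$ is defined by equations of degree at most $d$, then $\delta\le d^N$. Hence $B\le(2d)^{O(N^8)}$.

(2)\, Let $n\ge 2$ and let $p$ be a polynomial of degree $k$ with simple roots. The hypersurface $\sum_{i=1}^{n+1}p(x_i)^{n+1}=0$ has degree $\delta=(n+1)k$. It has $(\delta/(n+1))^{n+1}$ singular points which are cones over Calabi--Yau manifolds. So the bounds in Theorems \ref{main} and \ref{nonuni} must be exponential in $n$.
\end{remarks}

\section{Frames, sizes and adjoint forms}

The integer $n$ is fixed from now on, and $m\le n$ is the current dimension. All constants implied by $O(\cdot)$ are absolute.

\subsection{Points and frames}

Let $\KK=\CC((\tau^{\QQ}))$ be the field of Hahn series, with valuation ring $\KK^\circ$. It is algebraically closed and spherically complete, and its residue field is $\CC$. A \emph{point} of a function field $F$ is a $\CC$-embedding $a:F\to\KK$; we write $f(a)$ for the image of $f$. The centre of $a$ on a projective model is a closed point, and every closed point arises in this way.

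Let $u=(u_1,\dots,u_m)\in\KK^m$ be algebraically independent over $\CC$. A \emph{$u$-monomial} is an element of $\KK$ some positive power of which is a Laurent monomial in $u$. A \emph{frame} for $u$ is a tuple $t$ of $m$ algebraically independent $u$-monomials in $\KK^\circ$. Let $\cO_t\subset\KK^\circ$ be the henselization of $\CC[t]$ at the centre of the valuation. It is a ring of algebraic power series in $m$ variables.

The frame is \emph{thin} if $|t_2|=\dots=|t_m|=1$. The value group is $\QQ$, so any finite set of $u$-monomials in $\KK^\circ$ lies in $\cO_t$ for some thin frame $t$. Hence the rings $\cO_t$ form a directed system in which the thin frames are cofinal. Let $\cO[u]$ be their union. An element of $\KK$ is \emph{monomial for $u$} if it is a $u$-monomial times a unit of $\cO[u]$. The rings $\cO_t$ are factorial, so in $\cO[u]$ every factor of a monomial element is monomial.

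A \emph{specialization} of $\cO_t$ is a local $\CC$-embedding $w:\cO_t\to\KK^\circ$. It preserves residues and extends continuously to $\widehat\cO_t$. If $t$ is thin, there is $\epsilon>0$ such that
\begin{equation}\label{thin}
|w(f)|=|f|^{\epsilon}\quad\text{for all monomial }f\in\Frac\cO_t .
\end{equation}

We use the following standard facts.
\begin{enumerate}
\item[(F1)] A rational function $f$ on a normal variety is regular at a closed point if $|f(a)|\le1$ for all points $a$ centred there. Likewise, $f\in\Frac\cO_t$ lies in $\cO_t$ if $|w(f)|\le1$ for all specializations $w$.
\item[(F2)] An element of $\widehat\cO_t$ killed by all specializations is zero. An element of $\widehat\cO_t$ algebraic over $\cO_t$ lies in $\cO_t$.
\item[(F3)] Let $\cX\to T$ be a dominant, generically finite morphism from a normal variety to a smooth one. If it has a section over the henselization of $T$ at $o$, it is \'etale at the image of $o$.
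\end{enumerate}
For (F3), note that the section is an irreducible component of a normal scheme, hence a connected component.

\subsection{Data and their size}

Divisors are taken on smooth projective models of $F$ and are identified with their pull-backs. The one exception is $K$, the canonical divisor of the model in use. ``Free'' means base point free. We write $D\preceq D'$ if $D'-D$ is linearly equivalent to an effective divisor on all sufficiently high models. For $L$ free and big, $X_L$ is the normal projective model on which $L$ is ample.

\begin{definition}
A \emph{datum} of dimension $m$ is a triple $(F,L,\sigma)$, where $F$ has transcendence degree $m$, the divisor $L$ is free and big, and $0\ne\sigma\in H^0(L)$. Put $A=K+(n+2)L$. The datum has \emph{size} at most $S$ if
$$h^0(jA)\le(jS)^n\quad\text{for all }j\ge1 .$$
A tuple $u\in\KK^m$ \emph{uniformizes} a point $a$ of $F$ if $a$ maps the local ring of $X_L$ at its centre into $\cO[u]$, and maps a local equation of $\sigma$ to an element which is monomial for $u$.
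\end{definition}

The numbers $h^0(jA)$ do not depend on the model. A Jacobian is a section of $K+(m+1)L$, so $L\preceq A$. Also $K\preceq A$.

For $f\in F$ let $M_f$ be the pull-back of a point under the map $f$ to $\PP^1$, with $M_f=0$ if $f$ is constant. We say that $f$ has \emph{height} at most $h$ if $M_f\preceq hA$. Heights are subadditive under the four arithmetic operations. A derivation of $F$ has height at most $h$ if its polar divisor is $\preceq hA$.

\begin{lemma}\label{heights}
Let the datum have size at most $S$, and let $h\ge 1$ be an integer.
\begin{enumerate}
\item If $M\preceq hA$ is free and big, then $M^m\le(2(n+2)hS)^n$.
\item If $f$ has polar divisor $M$ and a derivation $\partial$ has polar divisor $J$, then the polar divisor of $\partial^jf$ is at most $(j+1)M+2jJ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Kawamata--Viehweg vanishing \cite{La}, $h^0(K+jM)$ is a polynomial in $j\ge1$ whose $m$-th difference is $M^m$. Hence $M^m\le2^mh^0(K+(m+1)M)$.

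(2) Applying $\partial$ increases a polar divisor $D$ by at most $D_{\rm red}+J$.
\end{proof}

The next lemma replaces choices which are general at each point by a bounded number of global choices.

\begin{lemma}\label{choices}
Let $Y$ be a variety of dimension $m$ defined over a countable algebraically closed field $k_0\subset\CC$. Let $G\subset Y(\CC)\times\CC^q$ be stable under $\operatorname{Aut}(\CC/k_0)$, and suppose that every fibre $G_x$ contains a nonempty Zariski open set. Then there are $v_0,\dots,v_m\in\CC^q$ such that every $G_x$ contains some $v_i$.
\end{lemma}

\begin{proof}
Take all the coordinates of the $v_i$ algebraically independent over $k_0$. The field $k_0(x)$ has transcendence degree at most $m$ over $k_0$, so some $v_i$ is generic over it. An automorphism of $\CC/k_0(x)$ moves this $v_i$ into the open set.
\end{proof}

\subsection{Adjoint forms}

Let $Y$ be a variety and let $R$ be a reduced divisor with no component in the singular locus. Put $\omega_Y^R=\varpi_*\omega_{\widetilde Y}(\widetilde R)$, where $\varpi:\widetilde Y\to Y$ is a resolution on which the strict transform $\widetilde R$ is smooth. This sheaf does not depend on $\varpi$.

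\begin{lemma}\label{adjoint}
\begin{enumerate}
\item If $\pi:Y\to\PP^m$ is finite and surjective, then $(\pi_*\omega_Y^R)(m+1)$ is globally generated.
\item Let $Y$ be affine, $g\in\cO(Y)$, and let $H$ be a component of $\{g=0\}$. Let $R$ be prime and $R'$ a component of $R\cap H$, or let both be empty. Suppose that $Y$ is smooth and $R+\operatorname{div}g$ is reduced with simple normal crossings at the generic point of $R'$ (of $H$, if $R$ is empty). Then every section of $\omega_H^{R'}$ is the Poincar\'e residue of $\eta/g$ for a section $\eta$ of $\omega_Y^R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the Grauert--Riemenschneider and Kawamata--Viehweg theorems to the outer terms of $0\to\omega_{\widetilde Y}\to\omega_{\widetilde Y}(\widetilde R)\to\omega_{\widetilde R}\to0$. We find that $\omega_{\widetilde Y}(\widetilde R)$ has no higher direct images on $Y$, and that $H^i((\pi_*\omega^R_Y)(j))=0$ for $i,j>0$. Castelnuovo--Mumford regularity gives (1).

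For (2), arrange that $\widetilde R+\widetilde H$ has simple normal crossings. By the vanishing just noted, the residue map $H^0(\omega_{\widetilde Y}(\widetilde R+\widetilde H))\to H^0(\omega_{\widetilde H}(\widetilde R|_{\widetilde H}))$ is onto. Its target contains $H^0(\omega_H^{R'})$, and $g$ multiplies its source into $H^0(\omega_Y^R)$.
\end{proof}

We also need a special case of Takayama's extension theorem \cite[Theorem 4.1]{Ta}.

\begin{theorem}[Takayama]\label{tak}
Let $P$ be a smooth prime divisor on a smooth projective variety. Let $M$ be a nef and big divisor whose augmented base locus does not contain $P$. Then $H^0(j(K+P+M))\to H^0(P,j(K_P+M|_P))$ is onto for all $j\ge1$.
\end{theorem}

\section{A model with bounded ramification}

Put
$$\lambda=(n+2)^{n^2+n},\qquad \mu=2^{n+2}(n+1)\lambda=(n+1)^{O(n^2)}.$$
In Sections 3--5 we fix a datum $(F,L,\sigma)$ of dimension $m\ge2$ and size at most $S$.

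Let $N=L+M$ with $M$ free, and let $X'=X_N$. This model dominates $X_L$. Suppose that $\xi=(\xi_0,\dots,\xi_m)\in H^0(N)^{m+1}$ defines a finite morphism $\pi:X'\to\PP^m$. Put
$$X^\circ=\{\xi_0\ne0\},\qquad b=(\xi_1/\xi_0,\dots,\xi_{m-1}/\xi_0),\qquad y=\xi_m/\xi_0 .$$
Let $R\subset X'$ be the reduced union of $\{\sigma=0\}$ and the ramification divisor $\Ram$ of $\pi$. When we work at a closed point $x\in X^\circ$, we translate the coordinates so that $b(x)=0$ and $y(x)=0$.

\begin{definition}
The tuple $\xi$ is \emph{good at $x$} if $\pi$ is finite, $x\in X^\circ$, and:
\begin{enumerate}
\item the generic fibre of $b$ is geometrically irreducible, and the curve $C_0=\{b=0\}\subset X^\circ$ is irreducible and not contained in $R$;
\item the local degree of $\pi$ at $x$ is at most $\mu$;
\item the germ of $\pi(R)$ at $0$ is defined by a Weierstrass polynomial $\Delta$ in $y$ of degree at most $\mu$.
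\end{enumerate}
\end{definition}

\begin{proposition}\label{albanese}
There are a positive integer $k\le S^{1/n}$ and a free divisor $M$, with $N=L+M\preceq2kA$, such that for every closed point $x\in X'$ a general $\xi$ is good at $x$.
\end{proposition}

\begin{proof}
{\bf Step 1. Choice of $k$.} Suppose that $h^0((n+2)^{j+1}A)>\lambda h^0((n+2)^jA)$ for all $j<i$. Then $\lambda^i\le((n+2)^iS)^n$, that is, $(n+2)^i\le S^{1/n}$. Hence there is $k\le S^{1/n}$ such that
$$h^0((n+2)kA)\le\lambda\dim V_0,\qquad\text{where } V_0=H^0(kA).$$

{\bf Step 2. Choice of $M$.} Let $Z$ be the support of $\operatorname{div}\sigma$ on a model where it has simple normal crossings. For $D$ free and big put $p_D(j)=h^0(K+Z+jD)$. This number is independent of the model and is monotone for $\preceq$. Since $Z=\lceil\epsilon\operatorname{div}\sigma\rceil$ for small $\epsilon>0$, Kawamata--Viehweg vanishing gives $p_D(j)=\chi(K+Z+jD)$ for $j\ge1$.

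For a nonzero subspace $V\subset V_0$, let $M_V$ be its moving part and put
$$\Phi(V)=\sum_{j=1}^{m+1}p_{L+M_V}(j).$$
We have $K+Z+(m+1)(L+M_V)\preceq(n+2)kA$, so $0\le\Phi(V)\le(n+1)\lambda\dim V_0$. A chain of hyperplanes leading from $V_0$ down to a line has $\dim V_0-1\ge\frac12\dim V_0$ steps. So it is impossible that $\Phi$ drops by more than $2(n+1)\lambda$ at each step. Therefore there is $V$ with $\dim V\ge2$ such that
\begin{equation}\label{stable}
\Phi(V)-\Phi(V')\le2(n+1)\lambda\quad\text{for every hyperplane }V'\subset V.
\end{equation}
Take $M=M_V$.

{\bf Step 3. Projection from $x$.} Let $N_x$ be the moving part of the system of sections of $N$ vanishing at $x$. Regard $V$ as a free system on $X'$, and let $V'$ be the hyperplane of sections vanishing at $x$. Then $L+M_{V'}\preceq N_x\preceq N$. Hence $N_x$ is big, and by \eqref{stable} the values of $p_N-p_{N_x}$ at $1,\dots,m+1$ lie in $[0,2(n+1)\lambda]$.

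Put $e=N^m$ and $z=Z\cdot N^{m-1}$, and let $g$ be the genus of a general intersection of $m-1$ members of $|N|$. Define $e_x,z_x,g_x$ in the same way for $N_x$. The $m$-th difference of $p_N$ is $e$. By adjunction and Riemann--Roch on the curve, its $(m-1)$-st difference at $1$ is $g-1+z+e$. Thus
\begin{equation}\label{drop}
e-e_x\le\mu/2,\qquad(g+z+e)-(g_x+z_x+e_x)\le\mu/2 .
\end{equation}

{\bf Step 4. Local estimates.} After translation, $\xi_1,\dots,\xi_m$ are general among the sections vanishing at $x$. Condition (1) follows from Bertini's theorem. The fibre $\pi^{-1}(0)$ contains $e_x$ unramified points outside $Z$ and outside the base locus of these sections. So the local degree at $x$ is at most $e-e_x$, which gives (2).

By Riemann--Hurwitz, the cycle $\pi_*(\Ram+2Z)$ has degree $2g-2+2e+2z$. We intersect it with the closure of the line $\{b=0\}$. The smooth projective model $\widetilde C_0$ of $C_0$ has genus $g_x$, has degree $e$ over the line, and meets $Z$ transversally in $z_x$ points. Away from $\pi^{-1}(0)$ it is the scheme-theoretic preimage of the line and lies in the smooth locus of $X'$. There it meets $\Ram$ in its own ramification divisor.

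Consider the divisor on $\widetilde C_0$ formed by the ramification and twice the points of $Z$. It has degree $2g_x-2+2e+2z_x$. A point of ramification index $i$ contributes at most $2i$ to it, and the $e_x$ points above contribute nothing. So its part over $0$ has degree at most $2(e-e_x)$. The intersection number of the cycle and the line at $0$ is therefore at most
$$2(g-g_x)+2(z-z_x)+2(e-e_x)\le\mu ,$$
by \eqref{drop}. This gives (3).
\end{proof}

\section{Wronskians and the formal fibres}

Fix $X'$ as in Proposition \ref{albanese}, a closed point $x$, and a tuple $\xi$ good at $x$. Let $\cO\subset\cO_x$ be the henselizations of $\bA^m$ at $0$ and of $X'$ at $x$. Let $\partial$ be the derivation of $F$ with $\partial b=0$ and $\partial y=1$.

\subsection{The Wronskians}

Dividing forms by $db_1\wedge\dots\wedge db_{m-1}\wedge dy$, we identify $H^0(X^\circ,\omega^R_{X'})$ with a module $\cM\subset F$. Let $\cM_j\subset\cM$ be the image of $H^0((\pi_*\omega_{X'}^R)(j))$. By Lemma \ref{adjoint}(1), $\cM_{m+1}$ generates $\cM$ over $\CC[b,y]$. Comparing orders along the divisors of the normal ring $\cO_x$, we see that
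\begin{equation}\label{poles}
\Delta^{j+1}\partial^j\cM\subset\cO_x\qquad(j\ge0).
\end{equation}

Put $l=\mu^2+m$. For $\eta=(\eta_1,\dots,\eta_l)\in\cM_{m+l}^{\,l}$ and $1\le i\le l$, let
$$W_i=\det(\partial^{p-1}\eta_q)_{1\le p,q\le i}.$$
Write $\jet(f)=(f,\partial f,\dots,\partial^{\mu-1}f)\in(\Frac\cO_x)^\mu$.

\begin{lemma}\label{eta}
A general $\eta$ has the following properties.
\begin{enumerate}
\item For every valuation ring $\mathcal V$ of $\Frac\cO$ dominating $\cO$, we have $\jet(\cM)\subset\sum_i\mathcal V\cdot\jet(\eta_i)$.
\item Each $W_i$ is nonzero on $C_0$ and has order $\le0$ on every branch of $C_0$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cN$ be the $\cO$-module generated by $\jet(\cM_{m+l})$. For $h\in\CC[b,y]$, the Leibniz rule expresses $\jet(hf)$ as an $\cO$-linear combination of the $\jet(y^if)$ with $i<\mu$. Hence $\jet(\cM)\subset\cN$. The module $\cN$ is torsion-free of rank at most $\mu^2$. Blow up $\Spec\cO$ so that it becomes locally free modulo torsion. The closed fibre has dimension less than $m$, so $\mu^2+m$ general elements of a generating space generate this bundle along the closed fibre. The centre of $\mathcal V$ lies in that fibre.

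(2) The map $\pi$ is \'etale at the generic point of $C_0$. Apply Lemma \ref{adjoint}(2) successively to $b_{m-1},\dots,b_1$, starting with the form $dy$ on $C_0$. We obtain an element of $\cM$ which equals $1$ on $C_0$. So for each branch some $f\in\cM_{m+1}$ has order $\le0$ on it. The tuple $(f,yf,\dots,y^{l-1}f)$ has $W_i=c_if^i$ with $c_i\in\CC^*$. Thus the condition on each branch holds for some $\eta$, and it is an open condition.
\end{proof}

We call the pair $(\xi,\eta)$ \emph{good at $x$} if $\xi$ is good at $x$ and $\eta$ has these two properties. We assume this for the rest of the section.

\subsection{Formal fibres}

We use the structure theory of non-archimedean curves \cite{BPR}. Since the residue characteristic is zero, finite \'etale covers of a disc are trivial, and connected finite \'etale covers of an annulus are Kummer covers \cite[\S6.3]{Be}.

Let $\beta\in\KK^{m-1}$ have algebraically independent coordinates of absolute value $<1$. The fibre $\{b=\beta\}$ of $X^\circ$ is a smooth connected curve over $\KK$; let $C$ be its smooth completion. The \emph{formal fibre} $\cC=\cC_\beta\subset C^{\rm an}$ is the set of points with centre $x$. The function $y$ makes $\cC$ a finite cover of the open unit disc, of degree at most $\mu$. The elements of $\cO_x$ are analytic functions on $\cC$ bounded by $1$.

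A point of $\cC(\KK)$ is \emph{special} if it lies on $R$ or is a zero of some $W_i$. An open disc in $\cC$ is \emph{plain} if it contains no special point and $y$ maps it isomorphically onto a disc. For a non-special $p\in\cC(\KK)$, let $\rho(p)\in(0,1]$ be the $y$-radius of the largest plain disc containing $p$.

\begin{lemma}\label{special}
\begin{enumerate}
\item The special points lie over at most $\nu_0=\mu+l^3\mu^2$ values of $y$.
\item Let $\sigma_x$ be a local equation of $\sigma$ at $x$. There is an integer $q$, independent of $\beta$, such that $|\sigma_x(p)|\ge\rho(p)^q$ for all non-special $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{poles}, $\Delta^{l^2}W_i\in\cO_x$. By Lemma \ref{eta}(2), its norm to $\cO$ has order at most $l^2\mu^2$ on the line $\{b=0\}$. Apply Weierstrass preparation to these norms.

(2) The function $\sigma_x$ divides a power of $\Delta$ in $\cO_x$. On a plain disc of radius $\rho$, the value $|\sigma_x|$ is constant and $\sup|\Delta|\ge\rho^\mu$.
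\end{proof}

Let $\zeta\in\cC$ be a point of type $2$, lying over the closed disc $|y-y_0|\le|r|<1$. Its residue field is the function field of a smooth projective curve $\Gamma_\zeta$, whose points are the directions at $\zeta$. Let $Y$ be the residue of $(y-y_0)/r$. For $f\ne0$ let $\overline f$ be the residue of a scalar multiple of $f$ of norm $1$ at $\zeta$; it is defined up to a factor in $\CC^*$. A direction $Q$ is \emph{finite} if $Y(Q)\ne\infty$. It is \emph{plain} if it is a plain disc with boundary $\zeta$.

The following proposition is the main point of the section. It says that no degeneration of the curve can be hidden from the Wronskians by a cancellation of zeros and poles.

\begin{proposition}\label{visible}
A finite direction $Q$ is plain if and only if $\ord_Q\overline W_i=0$ for all $i$.
\end{proposition}

\begin{proof}
The condition is clearly necessary. Assume that it holds. Let $\Omega$ be the connected component, in the direction $Q$, of the preimage of the open residue disc given by $Y(Q)$. If $\Omega$ does not meet $R$, it is a finite \'etale cover of that disc and so maps isomorphically. Then the $W_i$ have no poles on $\Omega$, hence no zeros, and $Q$ is plain. Suppose that $\Omega$ contains a point $P\in R$. We derive a contradiction.

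{\bf Step 1. A form with a pole at $Q$.} Join $P$ to $\zeta$ by an injective path in $\Omega$ which arrives through $Q$. Continue it by lifting the ray from $y(\zeta)$ to $\infty$. This gives an injective path in $C^{\rm an}$ from $P$ to a pole $P'$ of $y$.

The pointed curve $(C,P,P')$ is defined over a finite extension of $\CC(\beta)$ in $\KK$. By stable reduction (see \cite{dJ}) and resolution, some such extension has a smooth projective model over which the curve extends to a nodal family. We may assume that $P,P'$ extend to disjoint sections in the smooth locus, and that the family is smooth outside a simple normal crossings divisor. Let $\cY\to T$ be its restriction to a small affine neighbourhood of the centre. Thus $\CC[\beta]\subset\cO(T)\subset\KK^\circ$.

The path lies in the skeleton of the resulting pointed model of $C$ over $\KK^\circ$. It passes through a chain of distinct components of the special fibre. On each of them take a form with residues $1$ and $-1$ at the points where the path enters and leaves, and no other poles. On the other components take zero. This is a section of the dualizing sheaf twisted by $P+P'$. That sheaf has $H^1=0$, so after shrinking $T$ the section lifts to a section $\omega$ of $\omega_{\cY/T}(P+P')$.

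If $\zeta$ corresponds to a component, then $\omega$ reduces there to a form with a simple pole at $Q$. Otherwise $\zeta$ lies on the skeleton of an annulus or punctured disc on which $\omega$ is a unit of norm $1$ times $dz/z$, and the same holds. So $f=\omega/dy$ satisfies
$$|f|_\zeta=|r|^{-1}>1,\qquad\ord_Q\overline f<0 .$$

{\bf Step 2. We have $f\in\KK^\circ\cdot\cM$.} Let $\omega_T$ generate the canonical sheaf of $T$. Let $H\subset X^\circ\times T$ be the component of $\{b=\beta\}$ which is birational to $\cY$. The singularities of $\cY$ are Gorenstein and toric, hence canonical, and $P'$ has no centre on $H$. Therefore $\omega\wedge\omega_T$ is a section of $\omega_H^P$.

By generic smoothness, the functions $b_i-\beta_i$ and the divisor $R\times T$ are transversal at the generic point of $P$. Apply Lemma \ref{adjoint}(2) once for each $i$. It shows that $\omega\wedge\omega_T$ is the iterated residue of a form $\Theta/\prod(b_i-\beta_i)$, where
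$$\Theta\in(\cM\otimes\cO(T))\cdot db_1\wedge\dots\wedge db_{m-1}\wedge dy\wedge\omega_T .$$
Hence $f\in\cO(T)\cdot\cM$.

{\bf Step 3. Approximation by the $\eta_i$.} We may take $y_0$ transcendental over $\CC(\beta)$. Then $(\beta,y_0)$ defines a valuation ring dominating $\cO$. By Lemma \ref{eta}(1) there is $f'\in\sum\KK^\circ\eta_i$ such that $f-f'$ vanishes to order $\mu$ at every point of $\cC$ over $y_0$. By \eqref{poles}, $\Delta\cdot(f-f')$ is analytic and bounded by $1$ on $\cC$. By the maximum principle, so is its quotient by $(y-y_0)^\mu$. Since $|\Delta|_\zeta\ge|r|^\mu$, we get $|f-f'|_\zeta\le1$. Hence $\overline{f'}$ has a pole at $Q$.

{\bf Step 4. Orders of the Wronskians.} Choose a basis $f_1,\dots,f_l$ of $\sum\KK\eta_i$ which is orthonormal at $\zeta$ and adapted to the flag given by $\eta$. Then $\overline W_i$ is the Wronskian of $\overline f_1,\dots,\overline f_i$ with respect to $Y$. After a triangular change of basis, the orders $n_j=\ord_Q\overline f_j$ are distinct. If $e$ is the ramification index of $Y$ at $Q$, the Vandermonde determinant gives
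$$\ord_Q\overline W_i=n_1+\dots+n_i-e\,i(i-1)/2 .$$
All these numbers vanish, so $n_i=e(i-1)\ge0$ for every $i$. This contradicts Step 3.
\end{proof}

\subsection{Vertices and edges}

Call a point $\zeta\in\cC$ of type $2$ \emph{active} if some $\overline W_i$ is nonconstant. An active point is an \emph{Euler point} if there are $c\in\CC$ and $\gamma_j\in\CC$ with $d\log\overline W_j=\gamma_j\,d\log(Y-c)$ for all $j$. The other active points are \emph{vertices}. If $\partial W_i\ne0$, put
$$s_i=W_i/\partial W_i,\qquad\cT_i=\{s_i,\ \partial s_i\}\cup\{s_i\,\partial W_j/W_j: 1\le j\le l\}.$$
The elements of $\cT_i$ are the \emph{test functions}. Put $\nu_1=\mu(\nu_0+1)$ and $\nu=7\nu_1$, so that $\nu=\mu^{O(1)}$.

\begin{lemma}\label{vertex}
Suppose that $\overline W_i$ is nonconstant at $\zeta$.
\begin{enumerate}
\item At most $\nu_1$ directions at $\zeta$ are not plain, and $d\log\overline W_i$ has at most $2\nu_1$ zeros.
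\item The functions in $\cT_i$ have norm at most $1$ at $\zeta$, and their residues have degree at most $\nu$. One of these residues is nonconstant if and only if $\zeta$ is a vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
The degree of $Y$ is at most $\mu$. By Lemma \ref{special}(1), the directions which are not plain lie over at most $\nu_0+1$ values of $Y$. So their number, the number of zeros of $dY$, and $2g(\Gamma_\zeta)-2$ are all at most $\nu_1$. The forms $d\log\overline W_j$ are sections of one line bundle of degree at most $2\nu_1$. This gives (1).

We have $|s_i|_\zeta=|r|<1$, and $\overline s_i=dY/d\log\overline W_i$ has degree at most $3\nu_1$. The residues of the other test functions are $d\overline s_i/dY$ and $d\log\overline W_j/d\log\overline W_i$. Their degrees are at most $7\nu_1$ and $2\nu_1$. They are constant at an Euler point. Conversely, suppose that they are constant. Then $\overline s_i$ is an affine function of $Y$. It is nonconstant, because $dY$ has a multiple pole. Hence $\zeta$ is an Euler point.
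\end{proof}

\begin{lemma}\label{radius}
Let $p\in\cC(\KK)$ be non-special. If $\rho(p)<1$, the boundary $\zeta(p)$ of the largest plain disc containing $p$ is active. In all cases
\begin{equation}\label{rho}
\rho(p)^{-1}=\max\Big(1,\ \max_{i\le l,\ 1\le j\le\nu}\big|(\partial^jW_i/W_i)(p)\big|^{1/j}\Big).
\end{equation}
\end{lemma}

\begin{proof}
If all finite directions at $\zeta(p)$ were plain, or if $\zeta(p)$ were of type $3$, then $y$ would have degree one at $\zeta(p)$ and the disc could be enlarged. So $\zeta(p)$ is active, by Proposition \ref{visible}.

The $W_i$ are units on a plain disc, so Cauchy's inequality gives ``$\ge$'' in \eqref{rho}, even with all $j$ allowed. Suppose that $\rho(p)<1$ and that $\overline W_i$ is nonconstant at $\zeta(p)$. By Lemma \ref{vertex}(1), one of its first $\nu$ derivatives is nonzero in the direction of $p$. This gives equality.
\end{proof}

\begin{lemma}\label{edge}
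Every Euler point lies on the skeleton of an \emph{edge}. By this we mean an open set $\cA\subset\cC$ without special points which is a Kummer cover, of some degree $e\le\mu$, of a domain $\{r_1<|y-c|<r_2\}$, such that:
\begin{enumerate}
\item some $|W_i|$ is nonconstant on $\cA$;
\item the outer end of $\cA$ is a vertex, or $r_2=1$;
\item the inner end of $\cA$ is a vertex, or $r_1=0$ and it is a special point.
\end{enumerate}
Every zero or pole of $W_i$ in $\cC$ is the inner end of an edge on which $|W_i|$ is nonconstant.
\end{lemma}

\begin{proof}
By semistable reduction, the complement in $\cC$ of the special points and of finitely many points of type $2$ is a disjoint union of open discs and finitely many open annuli and punctured discs. On these pieces $y$ is \'etale and the $W_j$ are units. As the residue characteristic is zero, the discs are plain. On each of the other pieces, $y-c=z^e$ in a suitable coordinate $z$, and each $W_j$ is a monomial in $z$ times a function congruent to $1$. If one of these monomials is nonconstant, the type $2$ points on the skeleton of the piece are Euler points and its type $2$ ends in $\cC$ are active. Otherwise the piece has no active point.

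At an Euler point, Proposition \ref{visible} shows that $Y$ is unramified outside one finite value and $\infty$. So $\Gamma_\zeta\to\PP^1$ is a Kummer cover, and exactly two directions are not plain. One points inward and one outward, and each nonconstant $\overline W_i$ has nonzero order at both. Starting from the given Euler point, zero or pole, we join pieces across Euler points for as long as possible. The result is a connected finite \'etale cover of an annulus or punctured disc, and its ends are as stated.
\end{proof}

\subsection{Laurent coefficients}

Let $\cA$ be an edge of degree $e$ on which $|W_i|$ is nonconstant, and put $s=s_i$. On $\cA$, the function $s$ is a nonzero rational multiple of $y-c$ times a function congruent to $1$. Thus $s^{1/e}$ is a coordinate on $\cA=\{r_1<|s|<r_2\}$, and $\rho=|s|$ there. An analytic function on $\cA$ has an expansion $g=\sum a_\alpha(g)s^\alpha$ with $\alpha\in\frac1e\ZZ$. Put
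$$\theta(p)=\max\big(|s(p)|/r_2,\ r_1/|s(p)|\big)<1 .$$
If $|g|\le1$ on $\cA$, then $|a_\alpha(g)s(p)^\alpha|\le\theta(p)^{|\alpha|}$.

The terms of the expansion can be approximated by derivatives at $p$. Let $D=(s/\partial s)\,\partial$, so that $Ds^\alpha=\alpha s^\alpha$. Let $\Lambda_h$ be the set of rational numbers in $[-h,h]$ with denominator at most $\mu$. For $\alpha\in\Lambda_h$, let $\Pi_{\alpha,h}$ be the Lagrange polynomial equal to $1$ at $\alpha$ and to $0$ on the rest of $\Lambda_h$. Put
$$g^{[\alpha,h]}=\Pi_{\alpha,h}(D)g,\qquad g^{[\alpha]}=g^{[\alpha,\nu]} .$$
For $g\in F$ these are elements of $F$ which depend on $i$ but not on the edge. Nonzero rational numbers have absolute value $1$ in $\KK$. So, if $|g|\le1$ on $\cA$, then
\begin{equation}\label{interp}
\big|g^{[\alpha,h]}(p)-a_\alpha(g)s(p)^\alpha\big|<\theta(p)^h .
\end{equation}

\begin{lemma}\label{ends}
\begin{enumerate}
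\item The functions in $\cT_i$ are analytic and bounded by $1$ on $\cA$. For some $\varphi\in\cT_i$ and some $\alpha$ with $0<e\alpha\le\nu$ we have $|a_\alpha(\varphi)|r_2^\alpha=1$. If $r_1>0$, the same holds with $r_1$ in place of $r_2$ and with $-\nu\le e\alpha<0$.
\item We have $\theta(p)=\max|\varphi^{[\alpha]}(p)|^{1/|\alpha|}$, where $\varphi\in\cT_i$ and $0\ne\alpha\in\Lambda_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Boundedness follows from Lemma \ref{vertex}(2). At an end which is a vertex, $\overline W_i$ is nonconstant, so some $\varphi\in\cT_i$ has a nonconstant residue of degree at most $\nu$. The residue of $\varphi-a_0(\varphi)$ vanishes in the direction of $\cA$, to an order between $1$ and $\nu$. This order is the required $e|\alpha|$. If $r_2=1$, take $\varphi=s$ and $\alpha=1$. This proves (1), and (2) follows from (1) and \eqref{interp}.
\end{proof}

\section{Local resolution algorithm}

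\subsection{One step of the algorithm}

We attach to the datum $(F,L,\sigma)$ finitely many data of dimension $m-1$.

\medskip
{\bf Step 1. The model.} Choose $k$, $N$ and $X'$ by Proposition \ref{albanese}.

\medskip
{\bf Step 2. Projections and Wronskians.} Goodness is an algebraic property, so it is preserved by the automorphisms of $\CC$ over a field of definition. Apply Lemma \ref{choices} first to $\xi$ and then to $\eta$. We obtain at most $(m+1)^2$ pairs $(\xi,\eta)$ such that at every closed point of $X'$ one of them is good.

For each pair, the \emph{basic functions} are those among
\begin{gather*}
W_i,\qquad\partial^jW_i/W_i,\qquad\varphi,\qquad\varphi-j,\qquad\varphi^{[\alpha]},\qquad(\varphi^{[\alpha]})^{j}-(\psi^{[\alpha']})^{j'},\\
i\le l,\quad1\le j,j'\le\nu,\quad\varphi,\psi\in\cT_i,\quad\alpha,\alpha'\in\Lambda_\nu,
\end{gather*}
which are defined and nonzero.

\medskip
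{\bf Step 3. Slices.} A \emph{slice} is a prime divisor $P\subset X'$ such that $b:P\cap X^\circ\to\bA^{m-1}$ is dominant and some basic function has a zero or a pole along $P$.

By Lemma \ref{adjoint}(1), applied to $P$ and to the empty divisor, $P$ has a uniformizer $z_P$ which is a ratio of two sections of $K+P+(m+1)N$. For each $i$ with $1\le e=\ord_Ps_i\le\mu$, consider also the functions
\begin{equation}\label{extra}
s_i/z_P^e,\qquad(\varphi^{[\alpha]})^e/s_i^{e\alpha}\qquad(\varphi\in\cT_i,\ e\alpha\in\{1,\dots,\nu\}).
\end{equation}
Among the basic functions and the functions \eqref{extra}, those of order zero along $P$ are \emph{listed}. Define a datum $(F_P,L_P,\sigma_P)$ by
$$F_P=\CC(P),\qquad L_P=\Big(N+2\sum_{f\text{ listed}}M_f\Big)\Big|_P .$$
Here $P$ is replaced by its smooth strict transform on a high model. The section $\sigma_P$ is the product of $\xi_0$ with the numerators and denominators of all listed $f$, viewed as sections of the $M_f$.

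\begin{proposition}\label{size}
The functions $b$, $y$, the basic functions and the functions \eqref{extra} have height at most $\mu^{O(1)}S^{1/n}$. There are at most $(\mu S)^{O(n)}$ slices, and each datum $(F_P,L_P,\sigma_P)$ has size at most $\mu^{O(1)}S^{1+1/n}$.
\end{proposition}

\begin{proof}
Call a divisor small if it is $\preceq\mu^{O(1)}kA$. The divisor $N$ is small. So is the Jacobian divisor $J\in|K+(m+1)N|$ of $\pi$, which bounds the poles of $\partial$. The strict transform $\widetilde R$ is at most $J+\operatorname{div}\sigma$. The poles of the $\eta_i$ are bounded by $\widetilde R+J+l\operatorname{div}\xi_0$, which is small.

By Lemma \ref{heights}(2), the entries of the determinants $W_i$ have a common small polar bound. Hence the $W_i$ have small polar divisors. The other functions are obtained by a bounded number of further rounds, each involving $\mu^{O(1)}$ derivatives, sums or products. This proves the first assertion.

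There are $\mu^{O(1)}$ basic functions, and each $f$ gives at most $2M_f\cdot N^{m-1}\le2(M_f+N)^m$ slices. Lemma \ref{heights}(1) bounds this number.

Finally, $P\preceq M_f$ for a basic $f$, so $P$ is small. The divisor $L^+=N+2\sum M_f$ is small as well. Its augmented base locus does not contain $P$, because $N$ is ample on $X'$. By Theorem \ref{tak},
$$h^0\big(j(K_P+(n+2)L_P)\big)\le h^0\big(j(K+P+(n+2)L^+)\big)\le(j\mu^{O(1)}kS)^n .\qedhere$$
\end{proof}

\subsection{Lifting a uniformization from a slice}

\begin{lemma}\label{flow}
Let $T$ be smooth and $\cX$ normal, and let $\cX\to T\times\bA^1_Y$ be dominant and generically finite. Let $\Gamma$ be a smooth connected curve and $\gamma:\Gamma\to\cX$ a morphism over one point of $T$, such that $Y$ is \'etale on $\Gamma$. Suppose that the vector field $\partial/\partial Y$ is regular on $\cX$ along $\gamma(\Gamma)$. If $\cX\to T\times\bA^1$ is \'etale at one point of $\gamma(\Gamma)$, it is \'etale at all of them.
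\end{lemma}

\begin{proof}
The map $\gamma$ carries $d/dY$ to $\partial/\partial Y$ near the given point, hence everywhere. The Lie derivative therefore defines a connection on the coherent sheaf $\gamma^*\Omega_{\cX/T\times\bA^1}$. So this sheaf is locally free. It vanishes at one point, hence it is zero. Finally, a dominant unramified morphism to a normal variety is \'etale.
\end{proof}

\begin{proposition}\label{lift}
Let $a$ be a point of $F$, and let $(\xi,\eta)$ be a pair from Step 2 which is good at its centre $x\in X'$. Then one of the following holds.
\begin{enumerate}
\item The tuple $(b(a),y(a))$ uniformizes $a$.
\item There are a slice $P$, a point $a_1$ of $F_P$ with $b(a_1)=b(a)$, and an element $u_m$ equal to $y(a)-y(a_1)$ or to some $s_i(a)$, with the following property. Whenever $u'$ uniformizes $a_1$, the tuple $u=(u',u_m)$ uniformizes $a$.
\end{enumerate}
\end{proposition}

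\begin{proof}
Identify $F$ with its image under $a$. Then $a$ is a non-special point of $\cC=\cC_{b(a)}$. It is enough to find $r\in\cO[u]$, monomial for $u$, such that
\begin{equation}\label{crit}
\cO(X^\circ)\subset\cO[u]\quad\text{and}\quad r^j\,\partial^jW_i/W_i\in\cO[u]\quad(i\le l,\ j\le\nu).
\end{equation}
Indeed, take a frame $t$ for which all these elements lie in $\cO_t$. For every specialization $w$, the point $w\circ a$ has centre $x$, and \eqref{rho} gives $\rho(w\circ a)\ge|w(r)|$. By Lemma \ref{special}(2) and (F1), $\sigma_x$ divides a power of $r$. So it is monomial.

In Cases 2--4 below we choose a point $a_1\in\cC(\KK)$ which is a zero or a pole of a basic function. It is algebraic over $\CC(b(a))$, so it is a point of $F_P$ for a slice $P$. Let $u'$ uniformize it. Choose a thin frame $t$ for $u'$ such that $a_1$ maps $\cO(X^\circ)$ into $\cO_t$. By the definition of $\sigma_P$, it maps the listed functions to monomial elements. We enlarge $t$ whenever we need roots of such elements. For each specialization $w$ of $\cO_t$, the point $w(a_1)$ lies in the formal fibre $\cC_{w(b)}$ of the same point $x$, and Section 4 applies to it.

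\medskip
{\bf A construction for Cases 1 and 2.} Suppose given a smooth affine variety $T$ of dimension $m-1$ with $\CC[b]\subset\cO(T)\subset\KK^\circ$, and elements $r\ne0$ and $y_1$ of $\cO(T)$. Let $o\in T$ be the centre and put $Y=(y-y_1)/r$. Let $\cX$ be the normalization of the spectrum of the ring generated by
$$\cO(T),\qquad Y,\qquad\cO(X^\circ),\qquad r^j\partial^jW_i/W_i\quad(i\le l,\ j\le\nu).$$

We claim that $\partial/\partial Y=r\partial$ is regular at every closed point of $\cX$ over $(o,x)$. A point of $\CC(\cX)$ centred there gives a point $p$ of a formal fibre of $x$, and $\rho(p)\ge|r|$ by \eqref{rho}. The generators are analytic and bounded by $1$ on the open disc of radius $|r|$ around $p$. Hence so is every $f\in\cO(\cX)$. Cauchy's inequality gives $|(r\partial f)(p)|\le1$, and the claim follows from (F1).

\medskip
{\bf Case 1: $\rho(a)=1$.} Take $T=\bA^{m-1}$, $r=1$, $y_1=0$. On the plain disc of radius $1$, the elements of $\cO(\cX)$ are series in $\KK^\circ[[y]]$. Reducing the coefficients gives a formal branch in $\cX$, with parameter $y$, which passes through the centre of $a$ and lies over a branch of $C_0$. Near the generic point of $C_0$ we have $\cX=X^\circ$, and $\pi$ is \'etale there. Apply Lemma \ref{flow} to a small neighbourhood of this branch in the normalization of $C_0$. It shows that $\cX\to\bA^m$ is \'etale at the centre of $a$. So \eqref{crit} holds for $u=(b,y)$, whether or not the coordinates are translated.

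\medskip
{\bf Case 2: $\zeta=\zeta(a)$ is a vertex.} By Lemma \ref{vertex}, some test function $\varphi$ has a nonconstant residue. For some $j\le\nu$ this residue takes the value $j$ in a plain direction $Q_1$. Let $a_1$ be a zero of $\varphi-j$ in that direction, and put $u_m=y(a)-y(a_1)$.

By \eqref{rho} there is a $u'$-monomial $r\in\cO_t$ with $|r|=\rho(a_1)=\rho(a)$. By \eqref{rho} and \eqref{thin},
\begin{equation}\label{rw}
\rho(w(a_1))=|w(r)|\quad\text{for all specializations }w .
\end{equation}
Put $y_1=y(a_1)$, and choose $T$ so that its henselization at $o$ is $\cO_t$. Let $\Gamma\subset\Gamma_\zeta$ be the open set of plain directions. The elements of $\cO(\cX)$ are analytic and bounded by $1$ in each of these directions. Taking residues at $\zeta$ defines a morphism $\gamma:\Gamma\to\cX$ over $(o,x)$, and its image contains the centre of $a$.

Expand $f\in\cO(\cX)$ in powers of $Y$ at $a_1$. The coefficients lie in $\Frac\cO_t$. By \eqref{rw}, Cauchy's inequality and (F1), they lie in $\cO_t$. The series are algebraic, so by (F3) the map $\cX\to T\times\bA^1$ is \'etale at $\gamma(Q_1)$. By Lemma \ref{flow} it is \'etale at the centre of $a$. The henselian ring $\cO[u]$ contains $\cO_t$ and $Y=u_m/r$. It therefore contains $\cO(\cX)$, which gives \eqref{crit}.

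\medskip
In the remaining cases $\zeta(a)$ is an Euler point. So $a$ lies on an edge $\cA$, of degree $e$, on which some $|W_i|$ is nonconstant. Put $s=s_i$ and $u_m=r=s(a)$. Let $g$ be an element of $\cO(X^\circ)$ or one of the functions $s^j\partial^jW_{i'}/W_{i'}$. By \eqref{rho}, $g$ is bounded by $1$ on every edge on which $|W_i|$ is nonconstant, in every formal fibre of $x$. We must show that $g(a)\in\cO[u]$.

\medskip
{\bf Case 3: $r_1>0$.} Choose $(\varphi,\alpha)$ for the outer end and $(\psi,-\alpha')$ for the inner end, as in Lemma \ref{ends}(1). Consider the middle circle $|s|=\sqrt{r_1r_2}$. By \eqref{interp}, the function $(\varphi^{[\alpha]})^{e\alpha'}/(\psi^{[-\alpha']})^{e\alpha}$ has absolute value $1$ on this circle, and its residue is a nonconstant monomial. So it takes the value $1$ at a point $a_1$ of the circle. With $q=s(a)/s(a_1)$ we have $\theta(a_1)<|q|<\theta(a_1)^{-1}$.

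As in \eqref{rw}, $\rho(w(a_1))=|w(s(a_1))|<1$ for all $w$. By Cauchy's inequality and (F1), the elements $(s^j\partial^jW_{i'}/W_{i'})(a_1)$ lie in $\cO_t$ for all $j\ge0$. So their residues do not depend on $w$. They give the Taylor series of the $\overline W_{i'}$ at $\zeta(w(a_1))$. Hence that point is again an Euler point with $\overline W_i$ nonconstant, and $w(a_1)$ lies on an edge $\cA_w$. By Lemma \ref{ends}(2) and \eqref{thin} there is a $u'$-monomial $\vartheta$, with $\vartheta^{1/\mu!}\in\cO_t$, such that $\theta(w(a_1))=|w(\vartheta)|$ for all $w$.

Apply \eqref{interp} on all the edges $\cA_w$ and use (F1). For integers $h\ge|\alpha|$ we get
$$g^{[\alpha,h]}(a_1)\in\vartheta^{|\alpha|}\cO_t,\qquad g^{[\alpha,h+1]}(a_1)-g^{[\alpha,h]}(a_1)\in\vartheta^h\cO_t .$$
So these elements converge to some $c_\alpha\in\vartheta^{|\alpha|}\widehat\cO_t$. Moreover $w(c_\alpha)$ is the value at $w(a_1)$ of the term of exponent $\alpha$ in the expansion of $g$ on $\cA_w$.

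Choose $q^{1/\mu!}$ so that $q^{1/e}$ is the ratio of the values of the coordinate $s^{1/e}$ at $a$ and $a_1$. Take a frame $t'$ for $u$ such that $\cO_{t'}$ contains $\cO_t$ and the two elements $(\vartheta q^{\pm1})^{1/\mu!}$. These lie in the maximal ideal, so
$$G=\sum_\alpha c_\alpha q^\alpha$$
converges in $\widehat\cO_{t'}$.

Let $w$ be a specialization of $\cO_{t'}$. Then $w(G)=g(p)$ for a point $p\in\cA_w$ with $b(p)=w(b(a))$ and $s(p)=w(s(a))$. By (F2), $G$ satisfies the algebraic equation of $g$ over $\CC(b,s)$, and so $G\in\cO_{t'}$. When $w$ is the inclusion into $\KK^\circ$ we have $p=a$. Hence $g(a)=G\in\cO[u]$.

\medskip
{\bf Case 4: $r_1=0$.} Let $a_1$ be the inner end of $\cA$. It is a zero or a pole of $W_i$, and $\ord_Ps=e$. At $a_1$ we have Puiseux expansions $g=\sum_{\alpha\ge0}a_\alpha(g)s^\alpha$. Their coefficients lie in $F_P(\kappa^{1/e})$, where $\kappa=(s/z_P^e)(a_1)$. As $\kappa$ is monomial, we may assume that they lie in $\Frac\cO_t$.

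For $\varphi\in\cT_i$, the second function in \eqref{extra} has the value $a_\alpha(\varphi)^e$ at $a_1$. So these coefficients are zero or monomial. By Lemma \ref{edge}, $w(a_1)$ is the inner end of an edge $\cA_w$. By Lemma \ref{ends}(1) and \eqref{thin} there is a $u'$-monomial $\vartheta$, with $\vartheta^{1/e}\in\cO_t$, such that $\cA_w=\{0<|s|<|w(\vartheta)|\}$ for all $w$.

By (F1), $a_\alpha(g)\vartheta^\alpha\in\cO_t$. Hence $G=\sum a_\alpha(g)s(a)^\alpha$ converges in $\widehat\cO_{t'}$, for any frame $t'$ such that $\cO_{t'}$ contains $\cO_t$ and $(s(a)/\vartheta)^{1/e}$. The last paragraph of Case 3 now gives $g(a)=G\in\cO[u]$.
\end{proof}

\subsection{Curves}\label{curves}

The recursion stops at $m=1$, where $X_L$ is a smooth curve. Let $y$ be a ratio of two sections of $L$ with no common zero. If $y$ is finite and unramified and $\sigma\ne0$ at the centre $x$ of $a$, then $y(a)$ uniformizes $a$. There are $O(\deg A+\deg L)\le(\mu S)^{O(n)}$ other points $x$. For these, $y(a)-y(x)$ or $1/y(a)$ uniformizes $a$, by Puiseux's theorem.

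\section{Complexity bound of the algorithm}

\subsection{The initial datum}

Choose general linear forms $x_0,\dots,x_{n+1}$, and general linear combinations $f_0,\dots,f_n$ of the generators of $\cI$. Then $(x_0:\dots:x_n)$ is finite on $X$, and $(x_0:\dots:x_{n+1})$ maps $X$ birationally onto a hypersurface of degree $\delta$. The $f_i$ generate $\cI$ on the blow-up of $\cI$, so $\cI$ is integral over the ideal $(f_0,\dots,f_n)$.

Let $F=\CC(X)$. Let $\sigma$ be the product of all the forms $x_i$, $f_i$, $x_i-x_j$ and $f_i-f_j$ with $i<j$, and let $L=\cO(\deg\sigma)$. On the normalization of $X$ we have $\omega\subset\cO(\delta-n-2)$ and $h^0(\cO(j))\le\delta j^n+n$. So $(F,L,\sigma)$ has size at most $S=(2nd\delta)^{O(1)}$.

By Proposition \ref{size}, and since $(1+1/n)^n<3$, all the data in the recursion have size at most
\begin{equation}\label{Sstar}
S_*=\mu^{O(n)}S^3 .
\end{equation}

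Let $g$ be the tuple of the $2n+2$ functions $x_i/x_0$ $(i\ge 1)$ and $f_i/x_0^d$. It generates $F$. Let $\mathcal G$ be the set of the above factors of $\sigma$, each divided by the appropriate power of $x_0$. These are affine linear functions of $g$. If $u$ uniformizes $a$, their values at $a$ are monomial for $u$.

\begin{proposition}\label{tuples}
There are $E=S_*^{O(n^2)}$ and at most $E$ subvarieties of $\bA^{3n+2}$, of dimension $n$ and degree at most $E$, with the following property. Every point $a$ of $F$ is uniformized by a tuple $u$ such that $(g(a),u)$ is a generic point of one of them.
\end{proposition}

\begin{proof}
Apply Proposition \ref{lift} repeatedly, until its first alternative holds or the dimension is $1$. We get data with fields $F_n=F,F_{n-1},\dots,F_h$ and points $a^{(j)}$ of $F_j$. At each level there are $S_*^{O(n)}$ possibilities for the pair $(\xi,\eta)$, the slice and the form of the new coordinates. So there are $S_*^{O(n^2)}$ possibilities in all. Fix one.

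Let $b^{(j)}$ be the base coordinates at level $j$. At this level $O(n)$ functions are involved. They are $b^{(j)}$, $y$, possibly one $s_i$, and the restrictions of $b^{(j+1)}$, which are replaced by $g$ if $j=n$. If $j=1$ we also take the function of \S\ref{curves}. They all have height $S_*^{O(1)}$. By Lemma \ref{heights}(1), the closure $\Sigma_j$ of their image is a $j$-dimensional variety of degree $S_*^{O(n)}$.

The points $a^{(j)}$ give a point of the intersection of $\prod\Sigma_j$ with the linear space defined by the equations $b^{(j)}(a^{(j)})=b^{(j)}(a^{(j-1)})$. The map $b^{(j)}$ is generically finite on $\Sigma_{j-1}$, so at this point the intersection is quasi-finite over $\Sigma_n$. The point is therefore a generic point of an $n$-dimensional irreducible component. By the B\'ezout inequality, the sum of the degrees of the components is $S_*^{O(n^2)}$. Finally, $(g(a),u)$ is a linear image of this point.
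\end{proof}

\subsection{A bound for the frames}

The thin frames used so far depend on $a$ without any bound. We now replace them by finitely many. Fix one of the varieties $\Sigma$ of Proposition \ref{tuples}. The elements of $\mathcal G$ have minimal polynomials over $\CC(u)$ which, after clearing denominators, have total degree at most $E$. Let $G\in\CC[u]$ be the product of their discriminants and of their leading and constant coefficients. Its degree is at most $E_1=O(n^2E^2)$.

\begin{lemma}\label{cone}
Let $u$ uniformize $a$, with $(g(a),u)$ generic on $\Sigma$. Let $t$ be a frame for $u$ such that the $u_i$ are Laurent monomials in $t$. Suppose that $G(u)$ is a Laurent monomial in $t$ times a polynomial $G_1(t)$ with $G_1(0)\ne0$. Then, for some $e\le E$, every element of $\mathcal G$ is a Laurent monomial in $t^{1/e}$ times a unit of $\cO_{t^{1/e}}$.
\end{lemma}

\begin{proof}
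Let $t_1,\dots,t_h$ be the non-units of the frame. The integral closure of $\cO_t$ in $F\cdot\Frac\cO_t$ defines an irreducible normal analytic germ $\cX$, finite of some degree $e\le E$ over a polydisc. Outside $\{t_1\cdots t_hG_1=0\}$ this cover is \'etale and the elements of $\mathcal G$ are units. We show that the same holds at the general points of $\{G_1=0\}$. The lemma then follows from purity and Abhyankar's lemma.

If $h=n$, then $G_1$ is a unit. Otherwise $G_1$ is not identically zero on $\{t_1=\dots=t_h=0\}$. After an affine linear change of $t_{h+1},\dots,t_n$, it is a unit times a Weierstrass polynomial in the last coordinate $z$.

The frames $t'=(t'_1,\dots,t'_h,t_{h+1},\dots,t_n)$, where $(t'_1,\dots,t'_h)$ is a frame for $(t_1,\dots,t_h)$, are cofinal. Choose one with $\cO_t\subset\cO_{t'}$ in which the elements of $\mathcal G$ are Laurent monomials times units. Write small polydiscs for $t$ and $t'$ as $\mathbb B\times\mathbb D$ and $\mathbb B'\times\mathbb D$. Here $\mathbb D$ is a disc in $z$ which contains all the roots of the Weierstrass polynomial over $\mathbb B$. We have a map $\mathbb B'\times\mathbb D\to\cX$, which lies over the identity of $\mathbb D$ and over a map $\mathbb B'\to\mathbb B$ whose image has nonempty interior.

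Let $\mathbb B^\circ\subset\mathbb B$ be the complement of $\{t_1\cdots t_h=0\}$ and of the discriminant of the reduced Weierstrass polynomial. It is connected and dense. For $p\in\mathbb B^\circ$, consider the cover given by $\cX$ of the disc $\{p\}\times\mathbb D$ with the roots removed. Call a component of this cover \emph{trivial} if it has degree one and the elements of $\mathcal G$ have order zero at all its punctures.

A trivial component exists when $p$ lies in the image of $\mathbb B'$. The family of covers is topologically locally trivial over $\mathbb B^\circ$, so the union of the trivial components is open and closed in its total space. That space is connected, because $\cX$ is irreducible. Hence all components are trivial, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Cut $\mathbb R^n$ by the hyperplanes whose normal vectors have integer entries of absolute value at most $E_1$. There are $E^{O(n)}$ hyperplanes. The resulting fan has $E^{O(n^2)}$ complete flags of cones. By Cramer's rule, its rays have integer generators with entries $E^{O(n)}$. A barycentric subdivision therefore has $E^{O(n^2)}$ maximal cones, each spanned by $n$ integer vectors with entries $E^{O(n)}$.

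Let $a$ be a point of $F$, and take $u$ and $\Sigma$ from Proposition \ref{tuples}. The vector of valuations of the $u_i$ lies in a maximal cone, with generators $v_1,\dots,v_n$. Define a frame $t$ by $u_i=\prod_jt_j^{v_{j,i}}$. The monomials of $G$ are totally ordered by divisibility as Laurent monomials in $t$. So Lemma \ref{cone} applies. Replace $t$ by $t^{1/e}$.

If two functions and their difference are Laurent monomials times units, then one of the two divides the other (cf. \cite[Lemma 4.7]{BM1}). Hence for some $j\le n$ all the $x_i/x_j$ with $i\le n$ lie in $\cO_t$. Since $X\to\PP^n$ is finite and $\cO_t$ is normal, $\cO_t$ contains the local ring of $X$ at the centre of $a$. In the same way, the $f_i$ generate a principal monomial ideal of $\cO_t$. This ideal is integrally closed, so it equals $\cI\cdot\cO_t$.

Let $\widetilde X$ be the normalization of the closure of the point $(a,t)$ in $X\times\PP^n$. Its local ring at the centre lies in $\cO_t$, so $t$ is \'etale there by (F3). Let $U\subset\widetilde X$ be the largest open set on which $t$ is \'etale over $\bA^n$ and $\cI$ is locally generated by a monomial. We have obtained a chart which contains the centre of an extension of $a$.

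The variety $\widetilde X$ is determined by $\Sigma$, the cone, the integer $e$, and a component of the preimage of $\Sigma$ under an isogeny of the $u$-torus with exponents $E^{O(n)}$. By the B\'ezout inequality, the number of these charts and their degrees are at most
$$E^{O(n^2)}=S_*^{O(n^4)}=(d\delta)^{O(n^4)}(n+1)^{O(n^7)},$$
where we have used \eqref{Sstar}.

It remains to pass from points to arbitrary valuations. By flattening \cite{RG}, there is a normal projective model $X^+$ of $F$ whose normalization $\widetilde X^+$ in the function field of each chart dominates $\widetilde X$. The finite maps $\widetilde X^+\to X^+$ are open. So the preimages of the sets $U$ have open images in $X^+$. These images contain all closed points, and hence cover $X^+$. Let $v$ be any valuation of $F/\CC$. As $X^+$ is normal, every point of $\widetilde X^+$ over the centre of $v$ is the centre of an extension of $v$. So the charts form a local resolution. \qed

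\section{Appendix. Applications to divisors and multiplier ideals}

Take the charts of Theorem \ref{main}, and let $\mathcal D$ be the set of the irreducible components of all the divisors $V(\cI\cdot\cO_U)$. On a chart of degree at most $B$, the divisor of a nonzero generator of $\cI$ has degree at most $dB$. After increasing $c$, the set $\mathcal D$ therefore has at most $B$ elements, and the order of $\cI$ along each of them is at most $B$. Each element of $\mathcal D$ restricts to a multiple of a divisorial valuation of $\CC(X)$.

\begin{proof}[Proof of Theorem \ref{nonuni}]
By a theorem of Abhyankar \cite{Ab}, a divisor whose centre on a smooth variety has codimension at least $2$ is ruled.

Let $v$ be a non-uniruled divisor with centre in $V(\cI)$, and let $v'$ be an extension centred in some $U$. It is divisorial, and its residue field is finite over that of $v$. So it is not uniruled. Its centre is therefore a divisor of $U$, which belongs to $\mathcal D$. This proves the first assertion.

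By the same theorem, a non-uniruled exceptional divisor has its centre in the singular locus of $X$. A nonzero partial derivative of the equation of a general projection of $X$ to $\PP^{n+1}$ vanishes on this locus, but not on $X$. Apply the first assertion to the ideal which it generates, with $d=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
Let $A_X$ denote the log discrepancy. A regular function $f$ on an open set $X_0\subset X$ belongs to the multiplier ideal of $\cI^\gamma$ if and only if
$$v(f)+A_X(v)>\gamma\,v(\cI)$$
for all divisorial $v$ centred on $X_0$; see \cite{La}. We show that it suffices to test the valuations which come from $\mathcal D$.

We may assume that $v(\cI)>0$. Let $v'$ extend $v$ and have its centre in $U$, and let $J$ be the Jacobian of $\phi$ there. Let $D_j=\{t_j=0\}$ be the elements of $\mathcal D$ through the centre. Their images meet $X_0$. The ramification formula, applied to $v'$ and to the $D_j$, gives
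\begin{align*}
v(f)+A_X(v)=v'(fJ)+A_U(v')&\ge\sum_j\big(\ord_{D_j}(fJ)+1\big)v'(t_j)\\
&>\gamma\sum_j\ord_{D_j}(\cI)\,v'(t_j)=\gamma\,v(\cI).\qedhere
\end{align*}
\end{proof}

\end{document}
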